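# Two-body mobility edge of the Anderson–Hubbard model: Pinned pairs versus extended particles

Claude

*Autonomous unpublished manuscript*

## Abstract

Simulations of two particles in the three-dimensional Anderson–Hubbard model indicate that, at weak interaction, the mobility edge of the pair lies at twice the single-particle edge $\varepsilon_c$. Existing localization theorems require all accessible single-particle states to be localized, and therefore cover at most half of the corresponding energy window. We prove that the effective model of the pair is exponentially localized at every energy below $2\varepsilon_c$ if the interaction $U$ is small enough. This holds in any dimension and at any disorder, with no assumption on the spectrum above $\varepsilon_c$. We also prove that the threshold for the motion of both particles never exceeds $2\varepsilon_c$ and converges to it as $U\to0$. At weak disorder in three dimensions, the method gives pair localization in the band tail for arbitrarily strong repulsion. The main tool is a joint probability bound for resonances that are coupled through an extended particle.

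## I. INTRODUCTION

Disorder can suppress quantum transport completely [1]. The standard example is the Anderson model on $\mathbb Z^d$,

$$h=-\sum_{\langle u,v\rangle}|u\rangle\langle v|+\sum_uV_u|u\rangle\langle u| ,$$

with independent $V_u$, uniform on $[-W/2,W/2]$. Its spectrum starts at $\varepsilon_{\min}=-2d-W/2$. Localization is proved at strong disorder and near the band edges [2–4]. In three dimensions the mobility edge $\varepsilon_c$ has long been known numerically [5], and a recent preprint proves the existence of extended states at weak disorder [6].

Two particles with a Hubbard interaction are described by

$$H=H_0+UP,\qquad H_0=h\otimes1+1\otimes h,\qquad P=\sum_u|u,u\rangle\langle u,u| .$$

Shepelyansky and Imry argued that the interaction helps the particles to propagate together [7]. Stellin and Orso computed the resulting mobility edge in three dimensions, first at zero total energy $E$ [8] and then as a function of $U$, $E$ and $W$ [9]. They found several metallic and insulating phases. Within their numerical accuracy, the phase boundary tends to $E=2\varepsilon_c$ as $U\to0$.

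Rigorous work has not reached this boundary. Few-body localization is known at strong disorder [10–12] and near the bottom of the spectrum [13]. Aizenman and Warzel proved it at weak interaction when $h$ is completely localized [11]. The closest result allowing a mobility edge is that of Fauser and Warzel for continuum models [14]. At weak repulsion it gives localization for

$$E<\varepsilon_{\min}+\varepsilon_c .\tag{1}$$

Above this energy, one particle can occupy a deep level and leave the other enough energy to be extended. The extended particle explores the whole sample, so that distant regions can no longer be treated as independent.

### Scope of the paper

We prove localization of the pair up to $2\varepsilon_c$. Measured from the bottom $2\varepsilon_{\min}$ of the band, this doubles the window (1), and we show that it is optimal. The localized phase has to be understood correctly: one particle stays pinned, while the other may escape.

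Section II recalls the effective model. Section III states the results and derives them from a joint estimate on resonances, which is the subject of Sec. IV. Section V concludes. Appendix A contains the single-particle estimates, and Appendix B the passage to real energies.

## II. EFFECTIVE MODEL FOR THE PAIR

We use the maximum norm on $\mathbb Z^d$, and $\Lambda_\rho(x)$ is the cube of radius $\rho$ about $x$. A subscript $S$ denotes the block of an operator on the set $S$. We write $g(w)=(h-w)^{-1}$ and $g^S(w)=(h_S-w)^{-1}$.

We define $\varepsilon_c\le+\infty$ by the usual fractional-moment condition. It is the supremum of those $\varepsilon_*$ for which some $Q<\infty$ satisfies

$$\mathbb E\,|g^{\Lambda_\rho(0)}_{0v}(w)|^{1/5}\le e^{-\rho/Q}\qquad(|v|=\rho\ge Q,\ \ \mathrm{Re}\,w\le\varepsilon_*).\tag{2}$$

The following facts are standard [4,15].

- One has $\varepsilon_c>\varepsilon_{\min}$. Below $\varepsilon_c$ the spectrum is almost surely simple and pure point, with exponentially decaying eigenfunctions.
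- *Finite-volume criterion* (Theorem 1.2 of Ref. [4]). Condition (2) holds if, at a single scale $\rho$, its left side is at most $c_d\min(1,W)\rho^{-3d}$. The proof gains a fixed factor per step of length about $\rho$, so $Q$ is then polynomial in $\rho$ and $1/W$.
- The moments $\mathbb E|g^S_{uv}|^s$ are at most $C_sW^{-s}$ for $s<1$.
- *Wegner and Minami estimates.* For $n=1,2$, the probability that $h_S$ has at least $n$ eigenvalues in an interval $I$ is at most $C(|S||I|/W)^n$.
- *Combes–Thomas estimate.* At distance at least $\delta\le1$ from the spectrum, a resolvent decays as $C\delta^{-1}e^{-c\delta\,\mathrm{dist}}$, uniformly in the diagonal terms.

Let $z=E+\mathrm i\eta$ with $0<\eta\le1$, and set $G=(H-z)^{-1}$ and $G_0=(H_0-z)^{-1}$. The effective model [9,16] is given by

$$K_{uv}=\langle u,u|G_0|v,v\rangle,\qquad T=\lambda+K,\qquad\lambda=1/U .$$

Our $K$ has the opposite sign to that of Ref. [9], so $G^{\rm p}=T^{-1}$ is the pair resolvent studied there. The resolvent identity gives, for any set $S$,

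$$G=G_0-G_0PG^{\rm p}PG_0,\tag{3}$$

$$T_S^{-1}=P_S\big[(H_0-z)-(H_0-z)(H_0+UP_S-z)^{-1}(H_0-z)\big]P_S ,\tag{4}$$

where $P_S=\sum_{u\in S}|u,u\rangle\langle u,u|$ and $T_S^{-1}$ is the inverse of the block $T_S$.

Call a real normalized eigenfunction $\phi$ of $h$ *low* if its energy satisfies $\varepsilon_\phi<E/2$. Let $\Pi$ project on the spectrum below $E/2$. On the line $w=E/2+\mathrm i\xi$ we have

$$\frac1{2\pi}\,{\rm p.v.}\!\int g(w)\,d\xi=\frac12-\Pi .\tag{5}$$

Integrating the identity $(H_0-z)[g(w)\otimes g(z-w)]=g(w)\otimes1+1\otimes g(z-w)$ gives

$$G_0=G_0(\Pi\otimes1+1\otimes\Pi)+\frac1{2\pi}\int g(w)\otimes g(z-w)\,d\xi .\tag{6}$$

For $E<2\varepsilon_c$ it follows that

$$K_{uv}(z)=2\sum_{\phi\ \rm low}\phi(u)\phi(v)\,g_{uv}(z-\varepsilon_\phi)+\frac1{2\pi}\int g_{uv}(w)g_{uv}(z-w)\,d\xi .\tag{7}$$

Every term contains a localized factor, so $K$ has short range. However, $g_{uv}(z-\varepsilon_\phi)$ depends on the potential everywhere, and we assume no regularity of it as $\eta\to0$.

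## III. TWO-BODY MOBILITY EDGE

### A. Position of the critical point

**Theorem 1.** *Suppose that one of the following holds.*

*(i) $\varepsilon_*<\varepsilon_c$ and $0<|U|\le U_0$, where $U_0=U_0(d,W,\varepsilon_*)\in(0,1]$ is small enough.*

*(ii) $d=3$, $W$ is below an absolute constant, $\varepsilon_*=-6-2W^{5/4}$, and $U>0$ is arbitrary.*

*Then there are $\beta,C>0$, independent of $U$, such that*

$$\mathbb P\big(|G^{\rm p}_{xv}(z)|>e^{-\beta|x-v|}\big)\le C\exp\big(-|x-v|^{\zeta}\big),\qquad\zeta=10^{-7},$$

*for all $x,v$, all $2\varepsilon_{\min}-2\le E\le2\varepsilon_*$ and all $0<\eta\le1$.*

Lower energies lie outside the spectrum. The bound is uniform in $\eta$. By the Fatou and Borel–Cantelli lemmas, for almost every such $E$ the function $G^{\rm p}_{xv}(E+\mathrm i0)$ almost surely decays with localization length at most $1/\beta$. The top of the band is covered by the symmetry $(E,U)\to(-E,-U)$.

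For two configurations let $D(\mathbf x,\mathbf x')=\min_{i,j}|x_i-x_j'|$. This is large only when both particles have moved far. We say that the system is *pinned below $E_0$* if there are $C,q,\zeta'>0$ such that

$$\mathbb E\,|\langle\mathbf x|G(E+\mathrm i\eta)|\mathbf x'\rangle|\le C\eta^{-q}\exp\big(-D(\mathbf x,\mathbf x')^{\zeta'}\big)\tag{8}$$

for all configurations, all $E\le E_0$ and all $0<\eta\le1$. The two-body mobility edge $E_c(U)$ is the supremum of such $E_0$.

**Theorem 2.** *For every $d$ and $W>0$,*

$$E_c(U)\le2\varepsilon_c\ \text{ for all }U,\qquad\lim_{U\to0}E_c(U)=2\varepsilon_c .$$

*For $d=3$ and small $W$, one also has $E_c(U)\ge-12-4W^{5/4}$ for all $U>0$.*

In the last case the band starts at $-12-W$. The theorem of Ref. [6] gives an interval of absolutely continuous spectrum for $h$, so $\varepsilon_c<0$ by symmetry. Granting that theorem, $E_c(U)$ lies strictly inside the band for every repulsion. Our proofs do not use Ref. [6].

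### B. Scales and resonances

Fix $\varepsilon_*$ and $Q$ as in (2), with $Q\ge\max(2,W,1/W,|\varepsilon_*|)$. Fix $z$ as in Theorem 1 and any $U\ne0$. In the proof of Theorem 1, the constants $C$ and $1/c$ are bounded by powers of $Q$ that depend only on $d$. Put

$$\mu=\frac1{40Q},\qquad\gamma=10^{-6},\qquad\alpha=10^{-4},$$

$$L_{k+1}=L_k^2,\qquad\ell_k=L_k^{1/8},\qquad M_k=e^{\ell_k},\qquad J_k=L_k^\gamma .$$

We take $L_0$ of the order of a sufficiently high power of $Q$, with $J_0$ an integer. This ensures all the comparisons between scales used below. When the level $k$ and the site $x$ are fixed, we drop the index $k$ and write

$$\Lambda=\Lambda_{4L}(x),\qquad B=\Lambda_{10L}(x),\qquad y_0=M^{-100},\qquad y_{m+1}=y_m^{1+\alpha}.$$

A cube $S=\Lambda_\rho(u)$ is *regular at $w$* if $w\notin\sigma(h_S)$ and $\|1_{S^c}h\,g^S(w)\delta_u\|<e^{-4\mu\rho}$. In that case, if $(h-w)\psi=0$ on $S$,

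$$|\psi(u)|\le e^{-4\mu\rho}\|1_{\Lambda_{\rho+1}(u)}\psi\| .\tag{9}$$

For each pair $u,v\in\Lambda_{20L}(x)$ with $|u-v|\ge\ell$, consider the two cubes of radius $\lfloor|u-v|/3\rfloor$ about $u$ and $v$. The site $x$ is *clean at level $k$* if the following conditions hold.

- (C1) For each pair and each real $w\le E/2$, one of the two cubes is regular.
- (C2) All these cubes are regular on the whole line $\mathrm{Re}\,w=E/2$.
- (C3) The eigenvalues of $h_B$ are at least $1/M$ from one another and from $E/2$.

Let $x_\phi$ be the lexicographically first site at which $|\phi|$ is maximal. A low eigenfunction is *attached* to $x$ at level $k$ if $x_\phi\in\Lambda_{5L}(x)$. The site $x$ is *resonant at level $k$* if either of the following holds.

- (R1) $\|g_{\Lambda_{5L}(x)}(z-\varepsilon_\phi)\|>M$ for some attached $\phi$.
- (R2) $\|T_{\Lambda_\rho(x)}(z)^{-1}\|>M$ for some $\rho\le2L$.

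Let $\kappa(x)$ be the highest level at which $x$ is resonant or not clean, with $\kappa(x)=-1$ if there is none.

**Lemma 1.** *Cleanness at level $k$ depends only on the potential in $\Lambda_{40L}(x)$, and fails with probability at most $e^{-c\ell}$. If $x$ is clean at all levels $j\ge k$, the following statements hold.*

*(a) Every attached $\phi$ obeys $|\phi(v)|\le Me^{-\mu|v-x_\phi|}$. Up to a sign, $(\varepsilon_\phi,\phi)$ is within $e^{-3\mu L}$ of an eigenpair of $h_B$, with eigenvector $\chi_a$. Different $\phi$ have different labels $a$, and we write $(e_a,\phi_a)$ for $(\varepsilon_\phi,\phi)$.*

*(b) Let $\mathcal N$ label the eigenvectors of $h_B$ with energy below $E/2$ and $\max_\Lambda|\chi_a|>e^{-\mu L/4}$. All these labels occur in (a). Let $A$ be the block on $\Lambda$ of the integral term in (7), computed with $g^B$ in place of $g$. With $\chi_a$ acting by multiplication,*

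$$\Big\|K_\Lambda(z')-A(z')-2\sum_{a\in\mathcal N}\chi_a\,g_\Lambda(z'-e_a)\,\chi_a\Big\|\le e^{-\mu L/5}$$

*whenever $\mathrm{Re}\,z'=E$ and $\mathrm{Im}\,z'\ge y_0$. This also holds at $z'=z$ if $\kappa(x)\le k$.*

*(c) If $\kappa(x)<k$, then $|K_{uv}(z)|\le M^4e^{-\mu|u-v|/2}$ for all $u\in\Lambda$ and $v\in\mathbb Z^d$.*

*(d) Let $\Omega$ be the set of configurations with at least one particle in $B$. If $\mathrm{Re}\,z'=E$ and $\mathrm{Im}\,z'\ge y_0$, restricting $H_0$ to $\Omega$ changes $K_\Lambda(z')$ by at most $e^{-\mu L/5}$.*

The proof is in Appendix A. By (4), the norms in (R1) and (R2) are at most $C/\eta$. Together with the Borel–Cantelli lemma, this shows that $\kappa(x)$ is almost surely finite.

A set is *$R$-connected* if its points are linked within it by steps of length at most $R$. A finite set $X$ is *$k$-sparse* if its points are more than $100L_k$ apart and, for every $R\ge1$, its $R$-connected subsets have at most $R^{2\gamma}$ points. The next estimate replaces independence and is proved in Sec. IV.

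**Proposition 1.** *For every $k$-sparse set $X$,*

$$\mathbb P\big(\kappa(x)=k\text{ for all }x\in X\big)\le\exp\big(-|X|\,\ell_k^{1/2}\big).$$

### C. The insulating phase

We now prove Theorem 1 by multiscale analysis [2,17]. In case (i), let $\mathcal A(x)$ be the sure event. In case (ii), put $\delta=W^{5/4}$ and let $\mathcal A(x)$ be the event $h_{\Lambda_{10L_0}(x)}\ge-6-\delta$.

*Input for case (ii).* Use Neumann bracketing on cubes of side $b=\lceil W^{-1/3}\rceil$. The kinetic gap is of order $b^{-2}\gg W$. By Temple's inequality, the lowest energy in a cube is at least $-6+\bar V-O(W^{4/3})$, where $\bar V$ is its mean potential. Hoeffding's inequality then gives, for small $W$,

$$\mathbb P\big(h_S\not\ge-6-\delta\big)\le|S|\exp(-W^{-1/2}/2).$$

With the Combes–Thomas estimate and the moment bound, this verifies the finite-volume criterion at $\rho=\lceil W^{-2}\rceil$. Hence (2) holds with $Q$, and so $L_0$, polynomial in $1/W$. In both cases, therefore, $\mathcal A(x)$ fails with probability at most $L_0^{-40d}$.

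*Bad sites are rare.* Call $x$ *$k$-bad* in any of the following three cases, and *$k$-good* otherwise.

1. Some $v\in\Lambda_{3L_k}(x)$, called a witness, has $\kappa(v)\ge k$.
2. $k=0$ and $\mathcal A(x)$ fails.
3. $k\ge1$ and $\Lambda_{2L_k}(x)$ contains $J_{k-1}$ sites that are $(k-1)$-bad and more than $200L_{k-1}$ apart.

We claim that

$$\mathbb P(x\text{ is }n\text{-bad})\le e^{-J_n/J_0}\qquad(n\ge1).\tag{10}$$

Proposition 1 for single sites makes the first case negligible. Otherwise we expand $x$ into a tree, as in dependent percolation [18]. We use case 3 repeatedly and stop at nodes that fall under case 1 or 2.

The witness of a leaf of level $k$ has $\kappa=k$ exactly, because the parent of that leaf has no witness. Since $J_{k+1}=J_k^2$, the numbers $n_k$ of leaves of level $k$ satisfy $\sum_kn_kJ_k=J_n$.

The witnesses of level $k$ form a $k$-sparse set. Indeed, witnesses below different nodes of level $j$ are more than $194L_j$ apart. Take the least $j\ge k$ with $R\le194L_j$. An $R$-connected set of witnesses then has at most $J_j/J_k$ points. This number is $1$ if $j=k$, and at most $L_{j-1}^{2\gamma}\le R^{2\gamma}$ otherwise.

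There are at most $J_n/J_j$ nodes of level $j$. Each has at most $L_j^{4d}$ choices of position, type and witness, so there are at most $L_0^{8dJ_n/J_0}$ trees. Every tree has either $J_n/(4J_0)$ leaves of level $0$ of the same type, or $2^{-k-1}J_n/J_k$ leaves of some level $k\ge1$. By Proposition 1, or by independence of the events $\mathcal A$, a given tree occurs with probability at most $L_0^{-10dJ_n/J_0}$. This proves (10).

*Good sites give decay.* Put $\beta_{k+1}=\beta_k-2L_k^{-1/2}$. We will choose $c\le\beta_0\le\mu/4$, so that $\beta_k\ge\beta_0/2$. We claim that if $x$ is $k$-good, $\psi$ is bounded and $T\psi=0$ on $\Lambda_{3L_k}(x)$, then

$$|\psi(x)|\le\sup_{|v-x|>L_k}e^{-\beta_k|v-x|}|\psi(v)| .\tag{11}$$

Consider $k=0$ in case (i). Take $\beta_0=\mu/4$ and $U_0M_0^4\sum_ve^{-\mu|v|/4}<1$. By Lemma 1(c) and the equation $\psi=-UK\psi$, a nonzero maximum of $e^{-\beta_0|v-x|}|\psi(v)|$ cannot lie in $\Lambda_{L_0}(x)$. This gives (11).

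In case (ii), $\mathcal N$ is empty and $A(z)$ is the kernel of $H_0$ restricted to $B\times B$. This restricted operator is at least $E+2\delta$, and a repulsion only raises it. Let $S=\Lambda_{3L_0}(x)$. Equation (4), the Combes–Thomas estimate and Lemma 1(b) give $|(T_S^{-1})_{xu}|\le Ce^{-c|x-u|}$, uniformly in $U>0$. Now (11) follows from Lemma 1(c) and

$$1_S\psi=-T_S^{-1}1_SK1_{S^c}\psi .\tag{12}$$

For the induction step, let $x=0$ be $(k+1)$-good. Let $I$ be the union of the intervals $[|v|-L_k,|v|]$ over the $k$-bad sites $v\in\Lambda_{2L_{k+1}}(0)$. These sites are covered by fewer than $J_k$ cubes of radius $200L_k$, so $|I|\le401J_kL_k$. Define

$$f(\rho)=(\beta_k-L_k^{-1/2})\,\big|[0,\rho]\setminus I\big|,\qquad\Psi(v)=e^{-f(|v|)}|\psi(v)| ,$$

and normalize $\max\Psi=1$. At a $k$-good site of $\Lambda_{2L_{k+1}}(0)$, the induction hypothesis gives $\Psi\le e^{-\sqrt{L_k}}$.

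At a $k$-bad site $v$ with $|v|\le L_{k+1}$, let $\rho$ be the right end of the component of $I$ containing $|v|$. Then $f(\rho)=f(|v|)$, and all sites with $\rho<|u|\le\rho+L_k$ are $k$-good. Apply (12) to $S=\Lambda_\rho(0)$. The absence of (R2) and Lemma 1(c), both at level $k+1$, give

$$\Psi(v)\le CL_{k+1}^{2d}M_{k+1}^5\big(e^{-\sqrt{L_k}}+e^{-\mu L_k/5}\big)<1,$$

since $\ell_{k+1}=L_k^{1/4}$. The maximum of $\Psi$ is thus attained at some $|v|>L_{k+1}$. There $f(|v|)\ge\beta_{k+1}|v|$, which proves (11).

*End of the proof.* For large $R=|x-v|$, choose $k$ with $L_k^4\le R<L_k^8$, and let $\psi=G^{\rm p}\delta_v$. By (10), all sites of $\Lambda_{R/2}(x)$ are $k$-good, except with probability $CR^de^{-J_k/J_0}$. By (11), the maximum of $e^{-\beta_0|u-x|/4}|\psi(u)|$ is then attained outside this cube.

Equation (4) and the uniform fractional-moment bound on $G$ give $\mathbb E|\psi(u)|^{1/2}\le C$. That bound is Theorem 2.1 of Ref. [11], and it also follows from Lemma 2 below with $n=1$. Hence $|\psi(u)|\le e^{\beta_0|u-x|/8}$ everywhere outside the cube, except with probability $Ce^{-cR}$. We obtain $|\psi(x)|\le e^{-\beta_0R/16}$. Since $J_k\ge R^{\gamma/8}$, Theorem 1 follows. ∎

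### D. Relation to the single-particle mobility edge

We prove Theorem 2, starting with the lower bounds. For $E<2\varepsilon_{\min}-2$, the Combes–Thomas estimate gives (8).

For the energies of Theorem 1, write $D=D(\mathbf x,\mathbf x')$ and choose $k$ with $L_k\le D<L_k^2$. If $x_1$ and $x_2$ are clean at all levels $j\ge k$, we can apply the proof of Lemma 1(c) to (6), using $\|g\|\le1/\eta$. This gives

$$|\langle\mathbf x|G_0|\mathbf x'\rangle|\le\eta^{-1}M_k^4e^{-\mu D/2}$$

outside an event of probability $C\exp(-cD^{1/16})$. Both $G_0$ and $G^{\rm p}$ always have norm at most $C/\eta$. Their matrix elements therefore satisfy bounds of the form (8) in $L^3(\mathbb P)$. Hölder's inequality in (3), summed over the two intermediate sites, gives (8) for $G$.

For the upper bound, assume (8) for some $U$ and $E_0$. We may take $q\ge1$ an integer and $\zeta'<1$. Choose $\mathbf x=(0,a)$ and $\mathbf x'=(v,a+v)$, and let $|a|\to\infty$ at fixed $z$. By the Combes–Thomas estimate, we may confine the particles to disjoint cubes of radius $|a|/3$. There they do not interact and they see independent potentials. Thus (8) holds, with $D=R=|v|$, for

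$$G'(z)=\langle0,0|(h\otimes1+1\otimes h'-z)^{-1}|v,v\rangle ,$$

where $h'$ is an independent copy of $h$.

Let $\tau=\tau_0+\mathrm it$ with $\tau_0=R^{\zeta'/2}$. Put $u(\tau)=\langle0|e^{-\tau(h-E_0/2)}|v\rangle$, and define $u'$ in the same way from $h'$. Then

$$u(\tau)u'(\tau)=-\frac1{2\pi\mathrm i}\oint e^{-\tau(z-E_0)}G'(z)\,dz .$$

We integrate along a rectangle of half-height $(1+|t|)^{-1}$ whose vertical sides are at distance one from the spectrum. The part with $\mathrm{Re}\,z\ge E_0$ contributes at most $C(1+|t|)$. By (8) and the Combes–Thomas estimate, the rest has mean modulus at most $C(1+|t|)^qe^{C\tau_0-R^{\zeta'}}$. Independence gives

$$(\mathbb E|u(\tau)|)^2=\mathbb E|u(\tau)u'(\tau)|\le C(1+|t|)^q .$$

By Fourier inversion, every smooth $F$ supported in a fixed bounded interval then satisfies

$$\mathbb E\,|\langle0|e^{-\tau_0(h-E_0/2)}F(h)|v\rangle|\le C\|F\|_{C^{q+2}} .\tag{13}$$

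Let $\varepsilon_*=E_0/2-3\delta$ with $\delta>0$. Take a smooth $f$ equal to $1$ below $\varepsilon_*+\delta$ and to $0$ above $\varepsilon_*+2\delta$. For $\mathrm{Re}\,w\le\varepsilon_*$ and $\mathrm{Im}\,w\ge R^{-N}$, split

$$g(w)=f(h)g(w)+(1-f(h))g(w).$$

The second term is a uniformly smooth function of $h$, so its matrix elements decay faster than any power. For the first we use (13) with $F(e)=e^{\tau_0(e-E_0/2)}f(e)/(e-w)$, cut off outside the spectrum. Its $C^{q+2}$ norm is at most $e^{-\delta\tau_0}$ times a power of $R$. Hence $\mathbb E|g_{0v}(w)|\le C_NR^{-N}$ for every $N$.

We pass to finite volume as in Ref. [19]. Let $S=\Lambda_R(0)$, $\mathrm{Im}\,w\ge0$ and $w'=w+\mathrm iR^{-N}$. By the Wegner estimate, $\|g^S\|\le R^{N/4}$ at both points, except with probability $CR^{d-N/4}$. The resolvent identity then gives

$$|g^S_{0v}(w)|\le R^{-N/2}+CR^{N/4}\sum_{R\le|u|\le R+1}|g_{0u}(w')| .$$

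The exceptional event is controlled by the Cauchy–Schwarz inequality and the moment of order $2/5$. For $N$ and then $R$ large, the finite-volume criterion holds. Thus $\varepsilon_*\le\varepsilon_c$, and letting $\delta\to0$ gives $E_0\le2\varepsilon_c$. ∎

### E. Continuous spectrum in the insulating phase

A standard scattering argument shows why Theorem 1 concerns the pair and not each particle separately.

**Proposition 2.** *If $\varepsilon_c<\infty$, then for every $U$, almost surely, $\sigma_{\rm ac}(H)\supseteq[\varepsilon_{\min},\varepsilon_c]+\sigma_{\rm ac}(h)$. This holds within the symmetric subspace.*

*Proof.* Let $\phi$ be an eigenfunction with $\varepsilon_\phi<\varepsilon_c$, and put $\mathcal J\psi=\phi\otimes\psi+\psi\otimes\phi$. The operator $H\mathcal J-\mathcal J(h+\varepsilon_\phi)=UP\mathcal J$ has trace norm $2|U|\sum_u|\phi(u)|<\infty$. By Pearson's theorem [20], $e^{\mathrm itH}\mathcal Je^{-\mathrm it(h+\varepsilon_\phi)}$ converges strongly on the absolutely continuous subspace of $h$.

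This subspace is orthogonal to $\phi$, so the limit is $\sqrt2$ times an isometry. It intertwines $h+\varepsilon_\phi$ with $H$. The energies $\varepsilon_\phi$ are dense in $[\varepsilon_{\min},\varepsilon_c]$, and the claim follows. ∎

For example, the point $E=-15$, $W=8$ is insulating in Ref. [9]. Here $\varepsilon_{\min}=-10$. If $h$ has absolutely continuous spectrum near $-5$, as the numerics of Ref. [5] suggest, then $H$ has such spectrum at this point for every $U$.

## IV. RESONANCES OF THE EFFECTIVE MODEL

Suppose that one particle is held in a box and the other is free. Shifting the potential of that box then changes the energy at least as much as an equal shift of all the other boxes together. This allows us to average over many boxes at once.

**Lemma 2.** *Let $B_1,\dots,B_n$ be disjoint finite sets and $\mathcal H_1,\dots,\mathcal H_n$ bounded self-adjoint operators depending on $V$. Suppose that adding constants $t_j$ to the potential on the sets $B_j$ changes $\mathcal H_i$ by $\sum_jt_jN_{ij}$. Suppose also that, for some fixed unit vectors $b_i$,*

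$$N_{ij}\ge0,\qquad N_{ii}-\sum_{j\ne i}N_{ij}\ge|b_i\rangle\langle b_i| .$$

*Then, for $\mathrm{Im}\,z>0$,*

$$\mathbb E\prod_{i=1}^n|\langle b_i,(\mathcal H_i-z)^{-1}b_i\rangle|^{1/2}\le\prod_{i=1}^nC|B_i| .$$

*Proof.* Following Ref. [21], condition on the potential outside the boxes and on its differences within each box. The remaining shifts $t_j$ are independent and uniform on intervals $I_j\subset[-W,W]$. The length $|I_j|$ is $W$ minus the range of $V$ on $B_j$, so $\mathbb E|I_j|^{-1}=|B_j|/W$. We bound the conditional density of $t_j$ by $3|I_j|^{-1}e^{-t_j^2/Q^2}$.

Let $F_i^+(t)$ and $F_i^-(t)$ be the $i$th matrix element at $z$ and at $\bar z$. Put $f_i^\pm=(\mp\mathrm iF_i^\pm)^{1/2}$. For real $t$ these two numbers are conjugate and have argument at most $\pi/4$ in modulus. As in Kolmogorov's argument for conjugate functions, $|F_i^+|^{1/2}\le f_i^++f_i^-$. It therefore suffices to bound by $C^n$ each of the integrals

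$$\int e^{-\sum_jt_j^2/Q^2}\prod_if_i^{\sigma_i}(t)\,dt,\qquad\sigma\in\{\pm1\}^n .$$

Shift the contour to $t-\mathrm is\sigma$, with $s$ increasing from $0$ to $1$. The imaginary part of the $i$th operator to be inverted is $-\sigma_i$ times

$$\mathrm{Im}\,z+s\sum_j\sigma_i\sigma_jN_{ij}\ \ge\ \mathrm{Im}\,z+s|b_i\rangle\langle b_i| .$$

All factors thus remain bounded and analytic, and the integral is unchanged. At $s=1$ the same inequality gives $|F_i^{\sigma_i}|\ge|\mathrm{Im}\,F_i^{\sigma_i}|\ge|F_i^{\sigma_i}|^2$. Hence $|f_i^{\sigma_i}|\le1$. ∎

We call $\delta_u$ and $(\delta_u\pm\delta_v)/\sqrt2$ *test vectors*. On $N$ sites there are $N^2$ of them up to sign, and a complex symmetric matrix obeys $\|F\|\le N\max_b|\langle b,Fb\rangle|$.

Let $B_1,\dots,B_n$ be disjoint sets and $S_1,\dots,S_n$ arbitrary sets, all with at most $N$ sites. For $Y\ge1$ and $\mathrm{Im}\,z'>0$, Lemma 2 implies

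$$\mathbb P\Big(\max_{e\in\sigma(h_{B_i})}\|g_{S_i}(z'-e)\|>Y\text{ for all }i\Big)\le\big(CN^5Y^{-1/10}\big)^n .\tag{14}$$

To see this, fix for each $i$ a test vector $b_i$ and the rank of the eigenvalue $e_i$. Each $b_i$ meets at most two boxes. We can therefore keep at least $n/5$ indices so that no retained $b_i$ meets another retained box. Now apply Lemma 2 and Markov's inequality to $\mathcal H_i=h+e_i$, for which $N_{ij}=\delta_{ij}+1_{B_j}$.

*Proof of Proposition 1.* Put $z'=z$ if $\eta\ge y_0$, and $z'=z+\mathrm iy_0$ otherwise. A site is *coarsely resonant* if (R1) or (R2) holds with $z'$ and $M^{1/2}$ in place of $z$ and $M$.

An *$m$-cluster* is a $y_m^{-2}$-connected component of $X$. It has at most $y_m^{-4\gamma}$ points. Let $S_m(x)$ be the union of the boxes $B$ about the points in the $m$-cluster of $x$. We call $x$ *tame* if

$$\|g_{S_m(x)}(z+\mathrm iy_m-\varepsilon_\phi)\|\le y_m^{-1/10}\tag{15}$$

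for all $m\ge0$ and all attached $\phi$.

Assign each $x\in X$ with $\kappa(x)=k$ to the first of the four classes below that applies. One class contains at least $n/4$ points, where $n=|X|$. For each class and each fixed subset of that size, we bound the probability by $e^{-n\ell^{3/4}}$. A sum over the at most $4\cdot2^n$ choices then proves the proposition.

1. *The site is not clean at level $k$.* These events are independent, and Lemma 1 applies.

2. *The site is coarsely resonant.* At least half of these sites are of the same type. For (R1), Lemma 1(a) lets us replace $\varepsilon_\phi$ by an eigenvalue of $h_B$, and we use (14) with $Y=M^{1/2}/2$.

   For (R2), fix $\rho$ and let $\mathcal H_i$ be $H_0+UP_{\Lambda_\rho(x_i)}$ restricted to $\Omega$. By Lemma 1(d) and (4), its resolvent at $z'$ has a block on $B_i\times B_i$ of norm at least $cM^{1/2}$. Here $N_{ij}$ counts the particles in $B_j$. The operator $N_{ii}-\sum_{j\ne i}N_{ij}$ is nonnegative on $\Omega$ and equals $2$ on $B_i\times B_i$. Lemma 2 gives a factor $M^{-1/4}$ per site. The choices of $\rho$ and of the test vector cost only a power of $L$.

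3. *The site is not tame.* For some $m$, at least $n/[8(m+1)^2]$ sites violate (15). Let $R=\lceil\ln^9(1/y_m)\rceil$. By sparseness, a fraction $(2R)^{-2\gamma}$ of these sites have disjoint cubes $\Lambda_R(x)$. By the decay in Lemma 1(a), each attached energy is within $y_m^3$ of an eigenvalue of $h_{\Lambda_R(x)}$. Equation (14), with $N\le y_m^{-\alpha}$ and $Y=y_m^{-1/10}/2$, gives a factor $y_m^{1/200}$ per retained site. The probability is therefore at most

   $$2^n\sum_{m\ge0}\exp\Big(-\frac{cn\ln^{9/10}(1/y_m)}{(m+1)^2}\Big).$$

   This is small enough, because $\ln(1/y_m)=100\ell(1+\alpha)^m$.

4. *The site is clean, tame and resonant, but not coarsely resonant.* Appendix B gives a factor $C|B|^5M^{-1/200}$ per site. ∎

## V. CONCLUSION AND OUTLOOK

We have proved that the two-body mobility edge tends to $2\varepsilon_c$ at weak interaction, the law observed numerically in Ref. [9]. Below this energy the effective model is exponentially localized for small $U$, even if one of the particles is extended. At weak disorder in three dimensions, the pair is localized below $-12-4W^{5/4}$ for every repulsion.

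The results have several limits. The constants $U_0$ and $\zeta$ are very small. The edge $\varepsilon_c$ is defined by (2), and we do not prove that it is the onset of absolutely continuous spectrum. The upper bound in Theorem 2 uses particles that start far apart, and it does not establish diffusion of pairs above $E_c(U)$. The molecular metal and the interaction-induced metal of Ref. [9] remain numerical findings.

Lemma 2 relies on one pinned particle balancing one free particle. It would be interesting to find its analogue for three or more particles.

## APPENDIX A: LOCAL FORM OF THE MATRIX $K$

We prove Lemma 1.

*Probability of cleanness.* By (2) and Markov's inequality, a cube of radius $\rho\ge\ell/4$ is regular at a fixed $w$ with $\mathrm{Re}\,w\le E/2$, except with probability $e^{-38\mu\rho}$. This remains true if the threshold of regularity is halved.

For (C1) we pass from fixed to variable energy, in the spirit of Ref. [22]. The real $w\le E/2$ at which a cube is not regular form a compact set with at most $C\rho^d$ components, since this set is defined by a rational function of that degree. If two such sets meet, one contains an endpoint of the other. The two cubes are independent, so this has probability at most $C\rho^de^{-38\mu\rho}$.

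For (C2), the Wegner estimate gives $\|g^S\|\le e^{4\mu\rho}$ on the whole line, except with probability $C\rho^de^{-4\mu\rho}$. It then suffices to test a mesh of spacing $e^{-16\mu\rho}$ in $|\mathrm{Im}\,w|\le e^{8\mu\rho}$. Condition (C3) follows from the Wegner and Minami estimates. A sum over pairs of sites gives the bound $e^{-c\ell}$.

*Part (a).* Every pair $u\in\Lambda_{5L}(x)$, $v\in\mathbb Z^d$ with $|u-v|\ge\ell$ is covered by (C1) and (C2) at some level $j\ge k$. One can take the least $j$ with $v\in\Lambda_{20L_j}(x)$.

By (9), a cube centred at the maximum $x_\phi$ cannot be regular at $\varepsilon_\phi$. The cube about $v$ is therefore regular, which gives the decay. Consequently $\|(h_B-\varepsilon_\phi)1_B\phi\|\le e^{-4\mu L}$. Condition (C3) and orthogonality give the rest of (a).

In particular, at most $|B|$ eigenfunctions are attached. Let $j(\phi)$ be the least level $j\ge k$ at which $\phi$ is attached. Applying (a) at each level gives, for $u\in\Lambda$,

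$$\sum_{j(\phi)>k}M_{j(\phi)}|\phi(u)|\le\sum_{j>k}CL_j^dM_j^2e^{-\mu L_{j-1}}\le e^{-\mu L/2}.\tag{A1}$$

*The vertical line.* Let $\psi=g(w)\delta_u$, with $u\in\Lambda$, $\mathrm{Re}\,w=E/2$ and $\mathrm{Im}\,w\ne0$. By (C3), $\|g^B(w)\|\le\nu:=\min(M,|\mathrm{Im}\,w|^{-1})$. From (C2), (9) and the identity $1_B\psi=g^B\delta_u-g^B1_Bh1_{B^c}\psi$, we obtain in turn

$$|\psi(v)|\le Me^{-\mu|u-v|}\|\psi\|,\qquad\|\psi\|\le2\nu,\qquad\|1_B\psi-g^B\delta_u\|\le e^{-4\mu L}\nu^2 .\tag{A2}$$

The integral of $\nu^2$ along the line is $4M$.

*Part (b).* Compare (5) for $h$ and for $h_B$, using (A2). For every $\chi_a$ with energy below $E/2$ and every $u\in\Lambda$, this gives

$$\chi_a(u)=\sum_{\phi\ \rm low}\phi(u)\langle\chi_a,\phi\rangle+O(e^{-3\mu L}).$$

If $a$ does not occur in (a), every attached $\phi$ has $|\langle\chi_a,\phi\rangle|\le e^{-3\mu L}$. By (A1), $|\chi_a(u)|\le2e^{-\mu L/2}$, so $a\notin\mathcal N$.

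In (7) we now drop the eigenfunctions without a label in $\mathcal N$, replace $\phi_a$ by $\chi_a$, and replace $g$ by $g^B$ in the integral. The factors $g_{uv}(z'-\varepsilon_\phi)$ are at most $1/y_0$ if $\mathrm{Im}\,z'\ge y_0$. They are at most $M_{\max(j(\phi),k+1)}$ if $z'=z$ and $\kappa(x)\le k$. Equations (A1) and (A2) give the stated error.

*Part (c).* For each low $\phi$, let $j\ge k$ be the least level with $x_\phi,v\in\Lambda_{5L_j}(x)$. By (a) and the absence of (R1), its term in (7) is at most

$$2M_j^3e^{-\mu(|u-x_\phi|+|x_\phi-v|)} .$$

There are at most $CL_j^d$ such terms. The distance in the exponent is at least $|u-v|$, and also at least $L_{j-1}$ if $j>k$. Summing over $j$ and bounding the integral by (A2) proves (c).

*Part (d).* Let $\Psi=G_0(z')|u,u\rangle$ with $u\in\Lambda$. Outside $\Omega$ both particles are outside $B$. Equation (6), part (a), (A1) and (A2) therefore give $\|1_{\Omega^c}\Psi\|\le e^{-\mu L/3}$. By the resolvent identity, restricting to $\Omega$ changes $1_\Omega\Psi$ by at most $Cy_0^{-1}e^{-\mu L/3}$. ∎

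## APPENDIX B: PASSAGE TO REAL ENERGIES

We bound the probability that given sites $x_1,\dots,x_n$ all belong to class 4. This requires $\eta<y_0$. Clusters now refer to these sites alone, which preserves (15). The argument is an induction on scales, modelled on the proof of the nonlinear Brascamp–Lieb inequality [23].

### 1. Reduction to bounded analytic functions

Condition as in Lemma 2, so that the potential is parametrized by the shifts $t\in\mathbb R^n$ of the boxes $B_i$. Put $r_m=y_m^{1-2\alpha}$, and divide $\mathbb R^n$ into cubes of side $r_0$. Fix one cube and keep only those $t$ in it for which all the sites are in class 4.

The vectors $\chi_a$ do not depend on $t$. By (C3), neither do the sets $\mathcal N$. Since $\|g^B\|\le2\nu$ under these small shifts, $A(z)$ and $A(z')$ are within $M^{-90}$ of one fixed real symmetric matrix $A$, namely $A(E)$ at a reference point.

For matrices $\Gamma_a$ on $B_i$ with positive definite imaginary part, and a test vector $b$, define

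$$\Phi_i=\frac{\langle b,\Gamma_ab\rangle}{\langle b,\Gamma_ab\rangle+\mathrm iM}\qquad\text{for (R1)},$$

$$\Phi_i=\frac{\mathrm i}M\Big\langle b,\Big[\Big(\lambda+A+2\sum_{a\in\mathcal N}\chi_a\Gamma_a\chi_a+\frac{\mathrm i}M\Big)_{\Lambda_\rho(x_i)}\Big]^{-1}b\Big\rangle\qquad\text{for (R2)} .$$

These functions are analytic, with $\mathrm{Re}\,\Phi_i>0$ and $|\Phi_i|\le1$. They are $M^2$-Lipschitz for the norm $\max_a\|\Gamma_a\|$.

Each site is resonant but not coarsely resonant. By Lemma 1(b), some choice of the type, of $a$ or $\rho$, and of $b$ therefore gives

$$\big|\Phi_i\big((g_{B_i}(z-e_a))_a\big)\big|\ge\frac1{3|B|},\qquad\big|\Phi_i\big((g_{B_i}(z'-e_a))_a\big)\big|\le2M^{-1/2}.\tag{B1}$$

There are at most $2|B|^3$ choices per site. Fix them, and let $\mathcal G$ be the set of retained $t$ at which all chosen labels occur in Lemma 1(a) and (B1) holds for every $i$. We will prove

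$$|\mathcal G|\le\big(C|B|^{1/2}r_0\theta\big)^n,\qquad\theta=y_0^{\alpha/2}=M^{-1/200}.\tag{B2}$$

Summing over choices and cubes, and using $\mathbb E|I_i|^{-1}=|B|/W$, then gives the required bound $(C|B|^5\theta)^n$.

### 2. Linearization

For $\tau\in\mathcal G$ and a label $a$ entering $\Phi_i$, let $p_{aj}=\|1_{B_j}\phi_a(\tau)\|^2$. By Lemma 1(a),

$$p_{ai}\ge\tfrac12,\qquad\sum_jp_{aj}\le1,\qquad p_{aj}\le e^{-\mu|x_i-x_j|}\quad(j\ne i).\tag{B3}$$

For a cluster $\mathcal C\ni i$ and $t\in\mathbb R^{\mathcal C}$, define

$$w_a^\tau(t,y)=z-e_a(\tau)-\sum_{j\in\mathcal C}p_{aj}(t_j-\tau_j)+\mathrm iyp_{ai},$$

$$u_i^\tau(t,y)=\mathrm{Re}\,\Big[\Phi_i\big((g_{B_i}(\tau;w_a^\tau(t,y)))_a\big)\Big]^{1/2}.$$

Here the potential inside $g$ is frozen at $\tau$. The function $u_i^\tau$ is harmonic in $(t_i,y)$, and $|\Phi_i|^{1/2}/\sqrt2\le u_i^\tau\le|\Phi_i|^{1/2}$.

From now on $\mathcal C$ is an $(m+1)$-cluster. We write $y=y_m$, $y'=y_{m+1}$ and $r=r_m$. Distances between shifts are taken in the maximum norm over $\mathcal C$ only.

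**Lemma 3.** *If $\tau,\tau'\in\mathcal G$ are both within $r$ of $t$, then $|u_i^\tau(t,y')-u_i^{\tau'}(t,y')|\le y^{1/3}$.*

*Proof.* Let $j\ge k$ be the least level with $e^{-\mu L_j}\le r$. Then $M_j\le r^{-1/10}$, and the cube $\Lambda_{10L_j}(x_i)$ meets no box outside $\mathcal C$. The two Hamiltonians on this cube differ by at most $2r$.

Let $\phi=\phi_a(\tau)$ and $\phi'=\phi_a(\tau')$. By Lemma 1(a) and (C3) at level $j$, each is within $Cr^{0.9}$ of an eigenvector of the first of these Hamiltonians. It is the same eigenvector, because both are close to $\chi_a$. Thus $\|\phi-\phi'\|\le Cr^{0.9}$.

Now use the exact identity

$$\big(e_a(\tau')-e_a(\tau)\big)\langle\phi,\phi'\rangle=\sum_{l=1}^n(\tau_l'-\tau_l)\langle\phi,1_{B_l}\phi'\rangle .$$

The terms with $l\notin\mathcal C$ are negligible by (B3). We obtain

$$|w_a^\tau(t,y')-w_a^{\tau'}(t,y')|\le Cr^{1.9}.$$

Next let $S=\bigcup_{l\in\mathcal C}B_l$ and $w_0=z+\mathrm iy'-e_a(\tau)$. Tameness and the identity $\mathrm{Im}\,g=(\mathrm{Im}\,w)g^*g$ give $\|g(\tau;w_0)1_S\|^2\le y'^{-1.1}$. For $|w-w_0|\le2r$ and $\mathrm{Im}\,w\ge y'/2$, the resolvent identity then gives

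$$\|g(\tau;w)1_S\|^2\le(1+4r/y')^2y'^{-1.1}\le y^{-1.11},\qquad\|g_S(\tau;w)\|\le y^{-1/8}.$$

Replacing $w_a^\tau$ by $w_a^{\tau'}$ therefore changes $g_S$ by at most $Cr^{1.9}y^{-1.11}$. Replacing $\tau$ by $\tau'$ on $\mathcal C$ changes it by at most $Cry^{-1/4}$, by a Neumann series.

The other boxes are at distance at least $y'^{-2}/2$ from $S$. By the Combes–Thomas estimate, their effect is at most $Cy'^{-2}e^{-c/y'}$. The total change is at most $y^{0.7}$. Hence $u_i$ changes by at most $(M^2y^{0.7})^{1/2}\le y^{1/3}$. ∎

### 3. Simultaneous smoothing

Fix a probability density on $\mathbb R$ that is bounded by $Ce^{-\sqrt{|t|}}$ and has Fourier transform supported in $[-1,1]$. Rescale it to width $s=y^{1-\alpha}$, and let $\omega$ be the product density on $\mathbb R^{\mathcal C}$. Sparseness gives $|\mathcal C|\le y^{-\alpha/10}$, so

$$\int_{|t|>r/3}\omega(t)\,dt\le\exp(-y^{-\alpha/3})\le y\,(\theta/3)^{|\mathcal C|}.\tag{B4}$$

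**Lemma 4.** *For $0\le\theta'\le1$, $\tau\in\mathcal G$ and $t^0\in\mathbb R^{\mathcal C}$,*

$$\int\omega(t-t^0)\prod_{i\in\mathcal C}\big(\theta'+u_i^\tau(t,y')\big)\,dt\le\int\omega(t-t^0)\prod_{i\in\mathcal C}\big(\theta'+Cy^\alpha+u_i^\tau(t,y)\big)\,dt .$$

*Proof.* The $i$th factor on the left is the real part of a bounded function that is analytic when all $\mathrm{Im}\,w_a>0$. Its Fourier transform in $t$ is therefore supported in the union of the cone generated by the vectors $(p_{aj})_j$ and the opposite cone. By (B3), its frequencies $\xi^{(i)}$ satisfy

$$|\xi^{(i)}_j|\le2e^{-\mu|x_i-x_j|}|\xi^{(i)}_i|\qquad(j\ne i).$$

Choose one frequency from each factor, and consider the coordinate $j$ that maximizes $|\xi^{(j)}_j|$. Since $\sum_{i\ne j}2e^{-\mu|x_i-x_j|}\le1/2$,

$$\Big|\sum_i\xi^{(i)}\Big|\ge\frac12\max_i|\xi^{(i)}_i| .$$

The integral against $\omega$ only sees total frequencies of size at most $1/s$. It is thus unchanged if, for every $i$, the $i$th factor is convolved in $t_i$ with a kernel whose Fourier transform equals $1$ on $[-3/s,3/s]$.

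Let $\Xi_s$ be such a kernel, obtained by rescaling a fixed Schwartz function. Let $\mathcal P$ be the Poisson kernel of height $y-y'$. Then $\mathcal P+(\Xi_s-\mathcal P*\Xi_s)$ is another such kernel. Its first term turns $u_i^\tau(t,y')$ into $u_i^\tau(t,y)$. Its second term has $L^1$ norm at most $Cy/s=Cy^\alpha$. Taking absolute values proves the lemma. ∎

### 4. Induction on scales

For any cluster $\mathcal C$, define

$$F_m(t)=\sup\Big\{\prod_{i\in\mathcal C}\big(\theta+u_i^\tau(t,y_m)\big):\ \tau\in\mathcal G,\ |t-\tau|<r_m\Big\},\qquad Z_m(\mathcal C)=\int_{\mathbb R^{\mathcal C}}F_m(t)\,dt ,$$

with $F_m(t)=0$ if there is no such $\tau$. This function is lower semicontinuous.

Let $\mathcal C$ again be an $(m+1)$-cluster. Suppose that $F_{m+1}$ does not vanish identically on the cube $|t-t^0|\le r/3$. Since $r_{m+1}<r/3$, some $\tau\in\mathcal G$ is at distance less than $r$ from every point of this cube. Lemmas 3 and 4 give

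$$\int_{|t-t^0|\le r/3}\omega(t-t^0)F_{m+1}(t)\,dt\le\int\omega(t-t^0)\prod_{i\in\mathcal C}\big(\theta+Cy^\alpha+u_i^\tau(t,y)\big)\,dt .$$

Inside the cube, the last product is at most $(1+Cy^{\alpha/2})^{|\mathcal C|}F_m(t)$, because $\theta\ge y^{\alpha/2}$. Also $F_m\ge\theta^{|\mathcal C|}$ there, so by (B4) the region outside the cube adds a relative error $O(y)$. Integrating over $t^0$, and using (B4) once more on the left, we find

$$Z_{m+1}(\mathcal C)\le(1+Cy_m^{\alpha/2})^{|\mathcal C|}Z_m(\mathcal C).$$

Now split $\mathcal C$ into its $m$-clusters $\mathcal C'$. By (B3), removing from $w_a^\tau(t,y)$ the indices outside the $m$-cluster of $i$ changes $u_i^\tau(t,y)$ by less than $y$. A supremum of products is at most the product of the suprema, so

$$Z_m(\mathcal C)\le(1+y_m^{\alpha/2})^{|\mathcal C|}\prod_{\mathcal C'}Z_m(\mathcal C').$$

The series $\sum_my_m^{\alpha/2}$ is bounded. The product of $Z_m$ over all $m$-clusters is therefore at most $C^n$ times its value at $m=0$.

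At $m=0$, the second bound in (B1) and Harnack's inequality in a product of half-planes give

$$u_i^\tau(t,y_0)\le C(r_0/y_0)^2M^{-1/4}=CM^{-0.21}\le\theta\qquad(|t-\tau|<r_0).$$

The set $\mathcal G$ lies in a cube of side $r_0$. The initial value is thus at most $(6r_0\theta)^n$.

For large $m$, all the sites form a single cluster. Take $\tau=t$ in the definition of $F_m$. Since $\eta>0$ and $y_m\to0$, the first bound in (B1) gives $F_m\ge(7|B|)^{-n/2}$ on $\mathcal G$ once $m$ is large enough. Hence

$$|\mathcal G|\,(7|B|)^{-n/2}\le(Cr_0\theta)^n ,$$

with $C$ independent of $\eta$. This is (B2). ∎
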